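\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\title[Direct images of relative pluricanonical bundles]
{A short proof of Fujino's theorem on direct images of relative
pluricanonical bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Ker}{\operatorname{Ker}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}

\begin{document}

\begin{abstract}
Fujino proved that the direct images of all relative pluricanonical
bundles of an algebraic fiber space become locally free and nef after one
generically finite base change, provided that the geometric generic fiber
has a good minimal model. We give a short proof that avoids the minimal
model program: local freeness is deduced from nefness on a blow-up of the
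base. The assumption on the generic fiber turns out to be unnecessary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

The study of positivity of direct images goes back to Griffiths
\cite{griffiths}, who showed that $f_*\omega_{X/Y}$ is semipositive when
$f:X\to Y$ is a smooth morphism of smooth projective varieties. We are
concerned with the numerical form of this property.

\begin{defn}[Nef locally free sheaves]\label{def-nef}
A locally free sheaf $\mathcal E$ of finite rank on a projective variety
$S$ is {\em nef} if the tautological quotient $\mathcal O(1)$ has
non-negative degree on every curve in $\mathbb P_S(\mathcal E)$. In
particular, the zero sheaf is nef.
\end{defn}

If $f$ has singular fibers, then the direct image of the relative
canonical bundle is still locally free and nef after a suitable
generically finite base change. This is due to Fujita, Zucker, and
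Kawamata (see \cite[Theorem 5]{kawamata}). For $m\geq 2$, Viehweg
established the weak positivity of $f_*\omega^{\otimes m}_{X/Y}$ (see
\cite[Theorem III]{viehweg}), which gives information only over a dense
subset of $Y$. Fujino obtained the following statement on the whole base.

\begin{thm}[{Fujino \cite[Theorem 1.6]{fujino}}]\label{thm-fujino}
Let $X$ and $Y$ be smooth projective varieties and let $f:X\to Y$ be
surjective with connected fibers. If the geometric generic fiber of $f$
has a good minimal model, then the following holds.
\begin{itemize}
\item[$(\star)$] There are a smooth projective variety $Y'$ and a
generically finite surjective morphism $\tau:Y'\to Y$ such that
$f'_*\omega^{\otimes m}_{X'/Y'}$ is locally free and nef for all
$m\geq 1$ and all resolutions $X'$ of the main component of
$X\times_YY'$. Here $f':X'\to Y'$ is the induced morphism.
\end{itemize}
\end{thm}

He conjectured that $(\star)$ holds with no condition on the fibers (see
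\cite[Conjecture 1.5]{fujino}). Our aim is a short proof of Theorem
\ref{thm-fujino}. Since minimal models play no role in it, it proves the
conjecture as well.

\begin{thm}[Main theorem]\label{thm-main}
Property $(\star)$ holds for every surjective morphism $f:X\to Y$ of
smooth projective varieties with connected fibers.
\end{thm}

Apart from textbook material, we use two theorems: the weak semistable
reduction of Abramovich--Karu \cite{ak} and the global generation theorem
of Popa--Schnell \cite{ps}. Both are also used in \cite{fujino}, and
neither asserts that a direct image is locally free.

Local freeness is the hard part of \cite{fujino}. There one constructs a
relative good minimal model, which rests on \cite{bchm} and
\cite{hacon-xu}, and controls its restriction to curves in the base by
inversion of adjunction. One then proves that its pluricanonical sheaves
are flat, and applies a torsion-freeness theorem to see that the number of
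their sections on a fiber is constant. We replace all of this with two
elementary lemmas, Lemmas \ref{lem-kernel} and \ref{lem-grass}.

\begin{say}[Outline of the proof of Theorem \ref{thm-main}]
Let $g:V\to S$ be a weak semistable reduction of $f$. Viehweg's fiber
product trick shows that $\mathcal E=g_*\omega^{\otimes m}_{V/S}$ is nef
{\em if} it is locally free, and the same is true after blowing up $S$. We
write $\mathcal E$ as the kernel of a map of vector bundles
$\mathcal K^0\to\mathcal K^1$. This gives a rational section of a
Grassmann bundle of $\mathcal K^0$. On a blow-up $T\to S$ which resolves
the section, the direct image of the pulled-back family is the
tautological subbundle. It is therefore locally free, and hence nef. But
the determinant of the tautological subbundle is anti-ample on the fibers
of the Grassmann bundle. So the rational section was already a morphism,
and $\mathcal E$ is locally free.
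\end{say}

\begin{rem}[Earlier work]\label{rem-earlier}
The nefness argument in Section \ref{sec3} is Fujino's (see
\cite[Section 5]{fujino}) and is built on \cite[(3.4)]{viehweg} and
\cite{ps}. We give it in full. Mild morphisms were introduced in \cite{ak}
and applied to pluricanonical direct images by Viehweg--Zuo, who showed
that these sheaves are reflexive (see \cite[Lemma 2.2]{vz}). The idea of
modifying the base of a mild morphism to make finitely many direct images
locally free appears in Viehweg's construction of nef extensions for
families with semi-ample canonical bundle \cite{viehweg2}. Lemma
\ref{lem-kernel} is a form of Grothendieck's complex (see
\cite[\S 5]{mumford}), and taking a closure in a Grassmann bundle is the
classical way to flatten a coherent sheaf (see \cite{raynaud}). What we
add is the observation that nefness makes this modification trivial, so
that one base serves for all $m$. It is in the spirit of the negativity
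lemma \cite[Lemma 3.39]{km}.

For analytic approaches to the positivity of these sheaves, see
P\u aun--Takayama \cite{pt} and Takayama \cite{takayama}. More recently,
Fujino--Takayama \cite{ft} proved local freeness and metric nefness of
$f_*(\omega_{X/Y}\otimes M)$ for weakly semistable K\"ahler morphisms and
Nakano semipositive $M$, which covers $m=1$. They too obtain local
freeness by restricting to curves. Finally, proofs of abundance and of
canonical non-vanishing in all dimensions have been announced in
\cite{openai}. Granting the existence of good minimal models, one can
deduce Theorem \ref{thm-main} from Theorem \ref{thm-fujino}. We use no
result of this kind.
\end{rem}

Section \ref{sec2} states the two theorems that we quote. In Section
\ref{sec3}, we show that the direct images are nef whenever they are
locally free. In Section \ref{sec4}, we deduce that they are always
locally free and prove Theorem \ref{thm-main}.

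The ground field is $\mathbb C$. Varieties are irreducible and reduced,
and locally free sheaves have finite rank.

\section{Preliminaries}\label{sec2}

We fix the notation and state the results on which the proof depends. For
morphisms $g:V\to S$ and $T\to S$, we write $g_T:V_T=V\times_ST\to T$ for
the base change, and $\mathcal L_T$ for the pull-back to $V_T$ of a sheaf
$\mathcal L$ on $V$.

\begin{say}[Relative canonical bundles]\label{say-omega}
If $g:V\to S$ is flat and projective with Gorenstein fibers, then the
relative dualizing sheaf $\omega_{V/S}$ is invertible, and
$(\omega_{V/S})_T\simeq\omega_{V_T/T}$ for every $T\to S$ (see
\cite[Sections 3.5 and 3.6]{conrad}). When $S$ is Gorenstein, so is $V$,
and $\omega_{V/S}\simeq\omega_V\otimes g^*\omega_S^{-1}$.
\end{say}

\begin{say}[Rational Gorenstein singularities]\label{say-can}
A variety $Z$ with rational Gorenstein singularities is normal and has
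canonical singularities (see \cite[Corollary 5.24]{km}). Hence
$\rho_*\omega_W^{\otimes m}\simeq\omega_Z^{\otimes m}$ for every
resolution $\rho:W\to Z$ and every $m\geq 1$.
\end{say}

\begin{say}[Subbundles]\label{say-sub}
A subsheaf $\mathcal R$ of a locally free sheaf $\mathcal F$ on a variety
is a {\em subbundle} if $\mathcal F/\mathcal R$ is locally free. Then
$\mathcal R$ is locally free, and its pull-backs are again subbundles.

Let $\delta:\mathcal F\to\mathcal G$ be a map of locally free sheaves.
{\em If a subbundle $\mathcal R\subset\mathcal F$ agrees with
$\Ker\delta$ on a dense open set, then $\mathcal R=\Ker\delta$.} Indeed,
the maps $\mathcal R\to\mathcal G$ and
$\Ker\delta\to\mathcal F/\mathcal R$ vanish generically and have
torsion-free targets, so both are zero.
\end{say}

We need only the following properties of weakly semistable morphisms
(cf.~\cite[Definition 2.1]{vz}).

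\begin{defn}[Mild morphisms]\label{def-mild}
A surjective morphism $g:V\to S$ from a projective variety to a smooth
projective variety is {\em mild} if
\begin{itemize}
\item[(i)] $g$ is flat, its fibers are Gorenstein, and its generic fiber
is geometrically integral;
\item[(ii)] for every surjective morphism $T\to S$ from a projective
variety with rational Gorenstein singularities, $V_T$ has rational
Gorenstein singularities.
\end{itemize}
\end{defn}

By (i), the scheme $V_T$ in (ii) is a variety. Taking $T=S$, we see that
$V$ has rational Gorenstein singularities. If $T$ in (ii) is smooth, then
$g_T$ is again mild, because (i) is preserved by the base change and
$V_T\times_TT'=V_{T'}$ for any $T'\to T$.

\begin{thm}[{Abramovich--Karu \cite[Theorem 0.3 and Section 6]{ak}}]
\label{thm-ak}
For $f:X\to Y$ as in Theorem \ref{thm-main}, there are a generically
finite surjective morphism $\tau:Y'\to Y$ from a smooth projective variety
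and a mild morphism $g:V\to Y'$ such that $V$ is birational over $Y'$ to
the main component of $X\times_YY'$.
\end{thm}

More precisely, \cite[Theorem 0.3]{ak} provides a weakly semistable $g$,
and \cite[Section 6]{ak} shows that weakly semistable morphisms are mild.
See also \cite[Section 2]{vz}.

\begin{thm}[{Popa--Schnell \cite[Theorem 1.4]{ps}}]\label{thm-ps}
Let $h:W\to S$ be a morphism of projective varieties with $W$ smooth and
$\dim S=n$. If $\mathcal A$ is an ample and globally generated line bundle
on $S$, then $h_*\omega_W^{\otimes m}\otimes\mathcal A^{\otimes m(n+1)}$
is globally generated for every $m\geq 1$.
\end{thm}

\section{Nefness of $g_*\omega^{\otimes m}_{V/S}$}\label{sec3}

In this section local freeness is a hypothesis. We follow
\cite[Section 5]{fujino}.

\begin{prop}\label{prop-nef}
Let $g:V\to S$ be mild and let $m\geq 1$. If
$\mathcal E=g_*\omega^{\otimes m}_{V/S}$ is locally free, then it is nef.
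\end{prop}

\begin{proof}
Starting from $V^0=S$, define the fiber powers $g^s:V^s\to S$ by the
cartesian squares
$$
\xymatrix{
V^s\ar[r]^{q}\ar[d]_{p}& V\ar[d]^{g}\\
V^{s-1}\ar[r]_{g^{s-1}}& S.
}
$$
Each $g^s$ is flat and surjective. By Definition \ref{def-mild} and
induction on $s$, each $V^s$ is a projective variety with rational
Gorenstein singularities. By \ref{say-omega} and flat base change,
$$
\omega_{V^s/S}\simeq q^*\omega_{V/S}\otimes p^*\omega_{V^{s-1}/S}
\quad\text{and}\quad
p_*q^*\omega^{\otimes m}_{V/S}\simeq (g^{s-1})^*\mathcal E.
$$
Since $\mathcal E$ is locally free, the projection formula and induction
give
$$
g^s_*\omega^{\otimes m}_{V^s/S}
\simeq g^{s-1}_*\bigl((g^{s-1})^*\mathcal E\otimes
\omega^{\otimes m}_{V^{s-1}/S}\bigr)
\simeq \mathcal E\otimes g^{s-1}_*\omega^{\otimes m}_{V^{s-1}/S}
\simeq \mathcal E^{\otimes s}.
$$

Fix a very ample line bundle $\mathcal A$ on $S$ and put
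$\mathcal M=\omega_S^{\otimes m}\otimes\mathcal A^{\otimes m(\dim S+1)}$.
We apply Theorem \ref{thm-ps} to a projective resolution of $V^s$. In view
of \ref{say-can}, it says that $\mathcal E^{\otimes s}\otimes\mathcal M$
is globally generated for every $s\geq 1$.

We may assume $\mathcal E\ne 0$. Let $\pi:\mathbb P_S(\mathcal E)\to S$ be
the projection. The line bundle $\mathcal O(s)\otimes\pi^*\mathcal M$ is a
quotient of $\pi^*(\mathcal E^{\otimes s}\otimes\mathcal M)$, so it is
globally generated. Thus
$$
s\,(\mathcal O(1)\cdot C)+\pi^*\mathcal M\cdot C\geq 0
$$
for every curve $C\subset\mathbb P_S(\mathcal E)$ and every $s\geq1$.
Letting $s\to\infty$, we get $\mathcal O(1)\cdot C\geq 0$.
\end{proof}

\section{Local freeness of $g_*\omega^{\otimes m}_{V/S}$}\label{sec4}

We now remove the hypothesis from Proposition \ref{prop-nef}. The first
lemma, which is standard, describes a direct image and all its base
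changes by a single map of vector bundles.

\begin{lem}\label{lem-kernel}
Let $g:V\to S$ be a flat morphism of projective varieties and let
$\mathcal L$ be a line bundle on $V$. Then there is a map
$d:\mathcal K^0\to\mathcal K^1$ of locally free sheaves on $S$ such that
$$
(g_T)_*\mathcal L_T\simeq\Ker(\mu^*d)
$$
for every morphism of varieties $\mu:T\to S$.
\end{lem}

\begin{proof}
By Serre vanishing, there is a very ample line bundle $\mathcal H$ on $V$
with $R^ig_*(\mathcal L\otimes\mathcal H^{\otimes k})=0$ for $i>0$ and
$k=1,2$. Since $g$ is flat, the two sheaves
$g_*(\mathcal L\otimes\mathcal H^{\otimes k})$ are locally free and their
formation commutes with every base change (see
\cite[Chapter III, Theorem 12.11]{hartshorne} and \cite[\S 5]{mumford}).
Choose sections $x_1,\ldots,x_N$ which generate $\mathcal H$, and consider
$$
0\longrightarrow\mathcal L\overset{\alpha}{\longrightarrow}
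(\mathcal L\otimes\mathcal H)^{\oplus N}
\overset{\beta}{\longrightarrow}
(\mathcal L\otimes\mathcal H^{\otimes 2})^{\oplus N^2},
$$
where $\alpha(u)=(x_iu)_i$ and $\beta((u_i)_i)=(x_iu_j-x_ju_i)_{i,j}$.
This sequence is exact: on the open set where $x_j$ generates
$\mathcal H$, an element $(u_i)_i$ of $\Ker\beta$ has the unique preimage
$u_j/x_j$. For the same reason its pull-back to $V_T$ is exact. Since
$(g_T)_*$ is left exact, $d=g_*\beta$ has the required property.
\end{proof}

The second lemma is the key point of the paper.

\begin{lem}\label{lem-grass}
Let $d:\mathcal K^0\to\mathcal K^1$ be a map of locally free sheaves on a
smooth projective variety $S$. Assume that, for every birational morphism
$\mu:T\to S$ from a smooth projective variety, the sheaf $\Ker(\mu^*d)$ is
nef if it is locally free. Then $\Ker d$ is a subbundle of $\mathcal K^0$.
\end{lem}

\begin{proof}
Let $U\subset S$ be a dense open set on which $d$ has constant rank. Then
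$(\Ker d)|_U$ is a subbundle of $\mathcal K^0|_U$, say of rank $r$. Let
$\pi:G\to S$ be the Grassmann bundle of $r$-dimensional subspaces of the
fibers of $\mathcal K^0$, and let $\mathcal R\subset\pi^*\mathcal K^0$ be
the tautological subbundle. The Pl\"ucker line bundle
$(\det\mathcal R)^{-1}$ is $\pi$-ample.

The subbundle $(\Ker d)|_U$ defines a section of $\pi$ over $U$. Let
$\Gamma\subset G$ be the closure of its image, and let $\nu:T\to\Gamma$ be
a projective resolution. Both $\pi|_\Gamma$ and $\mu=\pi\circ\nu$ are
birational:
$$
\xymatrix{
T\ar[r]^{\nu}\ar[dr]_{\mu}&\Gamma\ar@{^{(}->}[r]\ar[d]&G\ar[dl]^{\pi}\\
&S.&
}
$$
The subbundle $\nu^*(\mathcal R|_\Gamma)\subset\mu^*\mathcal K^0$ agrees
with $\Ker(\mu^*d)$ on $\mu^{-1}(U)$. By \ref{say-sub},
$$
\Ker(\mu^*d)=\nu^*(\mathcal R|_\Gamma).
$$
This sheaf is locally free, so it is nef by assumption. Its determinant is
then nef (see \cite[Theorem 6.2.12]{lazarsfeld}). As $\nu$ is surjective,
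$(\det\mathcal R)|_\Gamma$ is nef.

On the other hand, $\det\mathcal R$ has negative degree on every curve
contracted by $\pi$. Hence $\Gamma$ contains no such curve, and
$\Gamma\to S$ is finite. A finite birational morphism onto a normal
variety is an isomorphism. So $\mathcal R|_\Gamma$ is a subbundle of
$\mathcal K^0$ on $\Gamma\simeq S$ which agrees with $\Ker d$ on $U$. By
\ref{say-sub} again, it equals $\Ker d$.
\end{proof}

\begin{thm}\label{thm-mild}
If $g:V\to S$ is mild, then $g_*\omega^{\otimes m}_{V/S}$ is locally free
and nef for every $m\geq 1$.
\end{thm}

\begin{proof}
Take $d:\mathcal K^0\to\mathcal K^1$ as in Lemma \ref{lem-kernel} for
$\mathcal L=\omega^{\otimes m}_{V/S}$. Let $\mu:T\to S$ be a birational
morphism from a smooth projective variety. Then $g_T$ is mild, and
$$
\Ker(\mu^*d)\simeq (g_T)_*\omega^{\otimes m}_{V_T/T}
$$
by \ref{say-omega}. By Proposition \ref{prop-nef} for $g_T$, this sheaf is
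nef if it is locally free. Thus Lemma \ref{lem-grass} applies, and
$g_*\omega^{\otimes m}_{V/S}\simeq\Ker d$ is locally free. It is nef by
Proposition \ref{prop-nef} for $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $\tau:Y'\to Y$ and $g:V\to Y'$ as in Theorem \ref{thm-ak}. They do
not depend on $m$. Let $X'$ be any resolution of the main component of
$X\times_YY'$. Since $X'$ and $V$ are birational over $Y'$, they have a
common resolution $W$ over $Y'$. Applying \ref{say-can} to $W\to X'$ and
to $W\to V$, we obtain
$$
f'_*\omega^{\otimes m}_{X'/Y'}\simeq g_*\omega^{\otimes m}_{V/Y'}
$$
for every $m\geq 1$. The right hand side is locally free and nef by
Theorem \ref{thm-mild}.
\end{proof}

We end with two comments on the scope of the argument.

\begin{rem}
A smooth surjective morphism of smooth projective varieties with connected
fibers is mild. For such morphisms, Theorem \ref{thm-mild} gives an
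algebraic proof of \cite[Theorem 1.4]{fujino}, which is derived there from
Siu's invariance of plurigenera \cite{siu}.
\end{rem}

\begin{rem}
In the proof of Theorem \ref{thm-mild}, $\Ker d$ is a subbundle of
$\mathcal K^0$. Taking $T$ to be a point in Lemma \ref{lem-kernel}, we see
that
$$
g_*\omega^{\otimes m}_{V/S}\otimes\mathbb C(y)\longrightarrow
H^0(V_y,\omega^{\otimes m}_{V_y})
$$
is injective for every $y\in S$. We do not claim that it is surjective, or
equivalently that $d$ has constant rank. Minimal models enter
\cite{fujino} in order to make the number of sections on the fibers
constant, and local freeness does not require this.
\end{rem}

\end{document}
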